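\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Ver}{\mathrm{Ver}}

\begin{document}

\title{Graded rings of paramodular forms and definite quadratic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $p\ge 5$ be a prime that divides $N$ exactly once. We describe the paramodular forms of level $N$, together with their products, in terms of positive-definite lattices of rank five. In characteristic $p$ the description is a finite system of linear equations. It holds in every weight $k\le p-2$, including weight two, and it determines the whole graded ring once $p$ exceeds an absolute constant. In characteristic zero the graded ring consists of the automorphic forms for a $p$-arithmetic group on an explicit rigid space. This last result holds for orthogonal groups of every signature $(n,2)$ with $n\ge3$.
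\end{abstract}

\maketitle

\section{Introduction}

A paramodular form of level $N$ is a Siegel modular form of degree two for the stabilizer $K(N)\subset\mathrm{Sp}_4(\Q)$ of a symplectic lattice of type $(1,N)$. These forms make up a graded ring $M_*(K(N))$, the homogeneous coordinate ring of the compactified moduli space of $(1,N)$-polarized abelian surfaces. The ring was determined for $N\le4$ through the work of Igusa \cite{Ig}, Ibukiyama and Onodera \cite{IO} and Dern \cite{De}, and for $N=5,7$ by Williams \cite{Wi}. These computations rest on modular forms with very small divisors, which have to be found one level at a time. \\

For elliptic modular forms, Eichler's correspondence with definite quaternion algebras treats all prime levels at once. Its paramodular analogue was conjectured by Ibukiyama \cite{Ib} and proved in \cite{vH,RW,DPRT}. It compares paramodular forms with algebraic modular forms on a genus of positive-definite lattices of rank five. It is a statement about Hecke modules, so it says nothing about products. It also requires weight $k\ge3$. Weight two, which corresponds to abelian surfaces in the conjecture of Brumer and Kramer \cite{BK}, has instead been studied through Fourier and Fourier--Jacobi expansions \cite{PY,AIP}. Modulo a prime of good reduction, Serre \cite{Se} and Ghitza \cite{Gh} obtain all Hecke eigenvalues by evaluating forms at superspecial points, but this does not recover the space of forms of a given weight. \\

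In this note we recover the ring itself from the definite lattices, weight two included. Let $p\ge5$ be a prime with $p\,\|\,N$ and let $\F=\overline{\F}_p$. Take a positive-definite even lattice of rank five and determinant $2N$ which is isometric to $II_{2,2}\oplus A_1(N)$ at every prime $\ell\neq p$. The lattices $\Lambda$ that can be reached from it by Kneser's $p$-neighbor steps are permuted by a $p$-arithmetic group $\Gamma$, with finitely many orbits. They are the singular points of a tree of conics over $\F_p$. Each conic passes through $p+1$ lattices, namely its rational points. The $p^2+1$ conics through $\Lambda$ correspond to the isotropic lines $\F_pu$ in a complement $\overline\Lambda_e$ of the radical of $\Lambda/p\Lambda$, and $u$ determines a coordinate $t$ on its conic which vanishes at $\Lambda$. (See section 3 for details.)

Let $R_k$ be the space of $\Gamma$-invariant families of $k$-differentials $\eta$ over $\F$, one on each conic, which are regular outside the rational points and have the following property. For every $\Lambda$ there is a polynomial $P_\Lambda$ on $\overline\Lambda_e\otimes\F$ such that
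\begin{equation}\label{glue}
\eta=\Big(P_\Lambda(tu)+O(t^{k+2})\Big)\Big(\frac{dt}{t-t^p}\Big)^{k}\quad\text{on every conic through }\Lambda.
\end{equation}
This is a finite system of linear equations over $\F_p$. Let $M_*(K(N);\F)$ be the ring of paramodular forms over $\F$ in the geometric sense.

\begin{thm}\label{T1} For $0\le k\le p-2$ there are Hecke-equivariant isomorphisms $M_k(K(N);\F)\cong R_k$, under which products of modular forms correspond to products of differentials.
\end{thm}

\begin{thm}\label{T2} There is an absolute constant $k_0$ with the following property. If $p\ge k_0+2$, then $M_*(K(N);\F)$ is presented by bases of $R_1,\dots,R_{k_0}$ and by the relations of weight at most $k_0$ which these differentials satisfy. Moreover, for all $p\geq7$, every cusp form over $\F$ of weight at least $5$ lifts to characteristic zero.
\end{thm}

To reach characteristic zero we thicken the conics. In section 6 we glue two kinds of explicit affinoid subsets of the $p$-adic quadric to a rigid space $\fH$. Its definition involves only the definite lattice, and for lattices of rank three it gives Drinfeld's upper half-plane. Let $\cA_k(\Gamma)$ be the space of $\Gamma$-invariant analytic functions of degree $-k$ on the cone over $\fH$. The groups $\Gamma_L$ and $\Gamma$ for a general lattice are defined in section 2.

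\begin{thm}\label{T3} Let $L$ be an even lattice of signature $(n,2)$ with $n\ge3$, and let $p\ge5$ be a prime with $p\,\|\det L$. There is a positive-definite lattice of the same rank and determinant, isometric to $L$ at every $\ell\ne p$, whose $p$-arithmetic group $\Gamma$ satisfies $$M_*(\Gamma_L)\cong\cA_*(\Gamma)$$ as graded rings over $\mathbb{C}\cong\mathbb{C}_p$. In particular $M_*(K(N))\cong\cA_*(\Gamma)$, Hecke-equivariantly and in all weights.
\end{thm}

For $n=1$ the corresponding statement is the theorem of \v{C}erednik and Drinfeld \cite{BC}. For $n=19$, Theorem \ref{T3} applies to the lattices of polarized K3 surfaces. We have not computed $k_0$, and we do not carry out the linear algebra for any new level. In weight two, Theorem \ref{T1} bounds the dimension in characteristic zero only from above, because forms over $\F$ might not lift. Theorem \ref{T3} is exact in weight two but involves infinitely many coefficients. \\

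The proofs start from Rapoport--Zink uniformization \cite{RZ} and the known description of the supersingular locus \cite{MB,Yu,Oki}. The main step in Theorem \ref{T1} is to extend a section from the supersingular curve to the whole threefold, knowing only that its first $k+2$ Taylor coefficients fit together. The vanishing theorems for this use the Frobenius method of Deligne, Illusie and Raynaud \cite{DI} in the form given by Hara \cite{Ha}. For Theorem \ref{T3} we invert the period map over $\fH$, in the spirit of Hopkins and Gross \cite{HG}, and then adapt the pseudoconcavity argument of Andreotti and Grauert \cite{AG}. The space $\fH$ is different from the $p$-adic symmetric space of Darmon, Gehrmann and Lipnowski \cite{DGL}.

\section{Notation}

$W$ is the ring of Witt vectors of $\F$, $\mathfrak{o}$ is the ring of integers of $\mathbb{C}_p$, and $\varpi=\sqrt p$. We fix an isomorphism $\mathbb{C}\cong\mathbb{C}_p$. A quadratic form $Q$ has bilinear form $(x,y)=Q(x+y)-Q(x)-Q(y)$, and $\mathrm{Cl}$ denotes its Clifford algebra. \\

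$L$ is a lattice as in Theorem \ref{T3} and $V=L\otimes\Q$. The group $\Gamma_L\subset\Spin(V)$ consists of the elements that preserve $L$ and act trivially on $L^\vee/L$. For $L=II_{2,2}\oplus A_1(N)$ this is $K(N)$ \cite{GH}. \\

$V^+$ is the positive-definite space with $V^+_\ell\cong V_\ell$ for all $\ell\ne p$. The spaces $V_p^+$ and $V_p$ have the same determinant and opposite Hasse invariants. $\Lambda_0\subset V^+$ is an even lattice of determinant $\det L$ which is isometric to $L$ at all $\ell\ne p$. The group $\Gamma\subset\Spin(V^+)$ consists of the elements that preserve $\Lambda_0[1/p]$ and act trivially on its discriminant group. If $L$ splits a hyperbolic plane, then $\Lambda_0[1/p]$ is unique up to isometry by strong approximation. \\

$J\subset\mathrm{GSpin}(V_p^+)$ is the subgroup of elements whose spinor norm is a unit. Our isomorphisms are pullbacks along the Rapoport--Zink uniformization, and all local constructions commute with $J$. For $K(N)$ the isomorphisms therefore commute with the Hecke operators at primes $\ell\nmid N$, normalized for the orthogonal group. For example, $\ell^{3-k}T(\ell)$ becomes the sum over $\ell$-neighbors.

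\section{Lattices and conics}

An integral lattice in $V_p^+$ has \textbf{type} $r$ if its discriminant group is $\F_p^r$. The letter $\Lambda$ always denotes a lattice of type $1$, and $\Delta$ a lattice of type $3$. Lattices of type $1$ are maximal, so any two of them are joined by a chain of $p$-neighbors. The group $J$ is transitive on pairs $\Delta\subset\Lambda$. Since $V^+$ is definite, $\Gamma$ has finitely many orbits on these pairs, with finite stabilizers.

The form $Q/p$ defines a smooth conic $$C_\Delta\subset\PP(p\Delta^\vee/p\Delta).$$ Its rational points are the lines $p\Lambda/p\Delta$ with $\Lambda\supset\Delta$. After multiplying $Q$ by a fixed $p$-adic unit, every pair $\Delta\subset\Lambda$ has a \textbf{frame}
$$\Lambda=\langle e,u,u'\rangle\perp U,\qquad\Delta=\langle e,u,pu'\rangle\perp U,\qquad Q(ae+bu+cu')=pa^2-bc,$$
with $U$ unimodular. The conic is then parameterized by $pu'+te+t^2u$, and $t=0$ is the point $\Lambda$. Projection from this point identifies $C_\Delta$ with the line $\{e+tu\}$ on the quadric cone in $\PP(\Lambda/p\Lambda)$. So $t$ depends only on $e$ and $u$ modulo $p\Lambda$. We write $\Lambda_e=e^\perp\cap\Lambda$ and $\overline\Lambda_e=\Lambda_e/p\Lambda_e$. \\

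The orthogonal groups of $\Lambda$ and $\Delta$ are generated by reflections (\cite{OM}, 92:4). These are reflections in vectors $x$ with $Q(x)\in\Z_p^\times$, or in vectors of $p$ times the dual lattice with $Q(x)\in p\Z_p^\times$. An element of $J$ involves an even number of the second kind. Hence the stabilizer of $\Lambda$ in $J$ fixes $e$ modulo $p\Lambda$. We may therefore choose the signs of the vectors $e$ to be $J$-equivariant, and we always do so. For $n=3$ this completes the definition of $R_k$. Proposition \ref{curve} will show that \eqref{glue} does not depend on the remaining choice of $e$.

\section{The paramodular threefold in characteristic $p$}

In this section and the next, $\Gamma_L=K(N)$. Let $K'\subset K(N)$ be the subgroup acting trivially on $3$-torsion. It is neat, and the order of $G=K(N)/K'$ has no prime factor above $5$. The moduli space of $(1,N)$-polarized abelian surfaces $(A,\lambda)$ of level $K'$ has a projective toroidal compactification, flat over $W$ (\cite{La}; see also \cite{BCGP}, section 3). We use a $G$-invariant smooth cone decomposition. Let $X$ be the special fiber, $D$ its boundary and $\omega$ the Hodge line bundle. We need the following known facts.
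\begin{enumerate}
\item[(a)] Deformations of $(A,\lambda)$ along a nilpotent divided power thickening correspond to isotropic lifts of the Hodge filtration \cite{Me,RZ}. The only singularities of $X\setminus D$ are finitely many ordinary double points, which we call \textbf{nodes}. They are supersingular \cite{Yu}.
\item[(b)] Along $D$, the space $X$, its semi-abelian schemes and its logarithmic Kodaira--Spencer map are given by the charts of \cite{FC}, chapters III and IV. As $p^2\nmid N$, these are smooth torus embeddings over a point or over an elliptic curve over a modular curve of level prime to $p$. We may assume that $D$ has simple normal crossings.
\item[(c)] $\omega$ is pulled back from an ample bundle on the minimal compactification, where $D$ is contracted to a union of modular curves. There is an effective divisor $D'$ with support $D$ such that $-D'$ is relatively ample.
\end{enumerate}
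We put $M_k(K(N);\F)=H^0(X,\omega^k)^G$. Its dimension is at least $\dim M_k(K(N))$.

Let $\tX$ be the blowup of $X$ in the nodes. Its exceptional divisor $E$ is a disjoint union of copies of $\PP^1\times\PP^1$. On $\tX$ we write line bundles additively.

\begin{lem}\label{bundles} There are line bundles $\omega_1,\omega_2$ and smooth divisors $Z_1,Z_2$ on $\tX$ with the following properties. \\
(i) $\omega_1+\omega_2=\omega+E$, and the $\omega_i$ restrict to $\cO(-1,0)$ and $\cO(0,-1)$ on $E$. The bundle $\Omega^1(\log(D+E))$ contains $2\omega_1\oplus2\omega_2$ with quotient $\omega$. \\
(ii) $Z_i\sim(p-1)\omega_i-pE$. The divisor $Z_1+Z_2+D+E$ has simple normal crossings, and the conormal bundle of $Z_i$ is the subbundle $2\omega_i$ of (i). \\
(iii) Outside $E$, the divisor of the Hasse invariant is $Z_1+Z_2$. The curve $C=Z_1\cap Z_2$ is the normalization of the supersingular locus.
\end{lem}
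\begin{proof} (i) Let $\cE\subset\cH$ and $\cE'\subset\cH'$ be the Hodge filtrations on the first de Rham cohomology of $A$ and $A^\vee$. The isogenies $N\lambda^{-1}$ and $\lambda$ induce horizontal maps $\alpha:\cH\to\cH'$ and $\beta:\cH'\to\cH$. The bundles $\cH_1=\mathrm{im}\,\alpha=\ker\beta$ and $\cH_2=\mathrm{im}\,\beta=\ker\alpha$ are symplectic of rank two. By (a), $\alpha|_\cE$ has rank one except at the nodes, where $\cE=\cH_2$ and $\cE'=\cH_1$. Near a node the four entries of $\alpha:\cE\to\cH_1$ are coordinates subject only to $\det=0$. The same holds for $\beta$.

Along $D$ the maps between $\cE$ and $\cE'$ also have rank one. This is clear in toric rank two, since $p\,\|\,N$. In toric rank one, one map is bijective on the differentials of the torus and zero on those of the abelian part, and the other does the opposite. So on $\tX$ we have exact sequences of bundles
$$0\to\omega_2\to\cE\xrightarrow{\alpha}\omega_1-E\to0,\qquad0\to\omega_1\to\cE'\xrightarrow{\beta}\omega_2-E\to0.$$
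On $E$ the $\cH_i$ are constant and the $\omega_i\subset\cH_i$ are the two tautological bundles.

Outside $E$, the Kodaira--Spencer map identifies $\Omega^1(\log D)$ with the quotient of $\cE\otimes\cE'$ by the tensors $\beta(x)\otimes y-\beta(y)\otimes x$. These span $\omega_2\otimes\omega_1$, which gives the stated extension. The maps $2\omega_i\to\Omega^1$ are the second fundamental forms of $\omega_i\subset\cH_i$. So they extend across $E$, where they induce an isomorphism onto $\Omega^1_E$. Their cokernel in $\Omega^1(\log(D+E))$ is thus a line bundle which is $\omega$ outside $E$ and is trivial on $E$, by the residue. It is therefore $\omega$. \\

(ii) The Verschiebung $\cH\to\cE^{(p)}$ is horizontal and surjective. It induces a horizontal surjection $\cH_1\to p(\omega_1-E)$, and similarly for $\cH_2$. Let $h_i$ be its restriction to $\omega_i$, and let $Z_i$ be the divisor of $h_i$. Along $Z_i\setminus D$ the derivative of $h_i$ is the second fundamental form, so it generates $2\omega_i\subset\Omega^1$. Along $D$, the section $h_i$ is either a unit or the Hasse invariant of the abelian part, which has simple zeros on the modular curve by Igusa's theorem. This proves that the crossings are normal. The conormal bundle of $Z_i$ and $2\omega_i$ are subbundles of $\Omega^1(\log(D+E))|_{Z_i}$ which agree generically, so they are equal. \\

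(iii) Outside $E$ the Verschiebung on $\cE$ is triangular with diagonal entries $h_2,h_1$. It is nilpotent exactly where both vanish, and an abelian surface of $p$-rank zero is supersingular.
\end{proof}

By (ii), $(p+1)\omega_1\sim pE$ on $Z_1$. This gives the numerical equivalences
\begin{equation}\label{num}
\omega_1\equiv\tfrac{p}{p+1}E,\qquad\omega_2\equiv\omega+\tfrac1{p+1}E,\qquad C\equiv(p-1)\omega-\tfrac{p^2+1}{p+1}E\qquad\text{on }Z_1,
\end{equation}
and the same on $Z_2$ with the indices exchanged.

Let $Y$ be $\tX$ or a component of some $Z_i$. We measure \textbf{degrees} on $Y$ against the nef and big class $\omega$, normalized so that $\deg\omega=1$. The components of $D$ and $E$ have degree zero, and a line bundle of negative degree has no sections. By \eqref{num}, $\omega\cdot C=(p-1)\,\omega^2\cdot Z_i$ for both $i$, so $\deg\omega_i=1/2$ on $\tX$. Thus the graded pieces of $\Omega^1_Y(\log(D+E))$ have degrees $1,1,1$ on $\tX$ and degrees $2,1$ on $Z_i$.

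\begin{lem}\label{nef} The classes $(p+1)\omega-(p-1)E$ and $2\omega-\omega_i$ are nef. If $0<b<\frac{p-1}{p+1}a$, then $a\omega-bE-\varepsilon D'$ is ample for all small $\varepsilon>0$.
\end{lem}
\begin{proof} We have $Z_1+Z_2\sim(p-1)\omega-(p+1)E$. So the first class is a positive combination of $Z_1,Z_2$ and $E$, and it is ample on $E$. On $Z_i$ it is a positive combination of $C$ and $E$, by \eqref{num}. It has degree zero on each component of $C$, because such a component contains $p+1$ nodes \cite{Yu} and $\omega$ has degree $p-1$ on it \cite{MB}. Hence it is nef.

Next, $2\omega-\omega_1\equiv\omega+\frac1{p-1}(Z_2+E)$ is nef on $E$, and on $Z_2$ it is the nef class $\omega-\frac1{p+1}E$. The last claim follows because $\omega-\varepsilon(E+D')$ is ample.
\end{proof}

\begin{lem}\label{vanish} (i) Let $B$ be an ample $\Q$-divisor on $Y$ of degree at least $1$, with fractional part supported on $D+E$. Then $H^1(Y,\lfloor-B\rfloor)=0$. \\
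(ii) $H^i(\tX,k\omega-D)=0$ for $i>0$ and $k\ge5$.
\end{lem}
\begin{proof} Write $\Omega^j_B=\Omega^j_Y(\log(D+E))(\lfloor-B\rfloor)$ and let $F$ be the Frobenius of $Y$. By the Cartier isomorphism, $F_*\Omega^\bullet_{pB}$ is a complex with cohomology sheaves $\Omega^j_B$ (\cite{Ha}, section 3). Its boundaries $\mathcal{B}^j$ and cycles $\mathcal{Z}^j$ fit into exact sequences
$$0\to\Omega^0_B\to F_*\Omega^0_{pB}\to\mathcal{B}^1\to0,\quad0\to\mathcal{B}^1\to\mathcal{Z}^1\to\Omega^1_B\to0,\quad0\to\mathcal{Z}^1\to F_*\Omega^1_{pB}\to\mathcal{B}^2\to0.$$

(i) The graded pieces of $\Omega^1_{pB}$ have negative degree, so $H^0(\mathcal{B}^1)=0$. Hence $H^1(\Omega^0_B)$ injects into $H^1(\Omega^0_{pB})$, and by iteration into $H^1(\Omega^0_{p^rB})$. This vanishes for large $r$ by Serre's theorem.

(ii) Let $Y=\tX$ and $B=p^r(a\omega-\varepsilon(E+D'))$ with $a\ge2$ and $r\ge0$. Then $H^0(\Omega^1_B)=H^0(\Omega^2_{pB})=0$ by degrees. The divisors $pB-2\omega_i$ and $pB-\omega$ are ample by Lemma \ref{nef}, so $H^1(\Omega^1_{pB})=0$ by (i). The sequences give $H^1(\mathcal{Z}^1)=0$ and then $H^1(\mathcal{B}^1)=0$. So $H^2(\Omega^0_B)$ injects into $H^2(\Omega^0_{pB})$. It follows as before that $H^i(\tX,-a\omega)=0$ for $i<3$.

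The canonical class is $3\omega+E-D$ by Lemma \ref{bundles}. Serre duality gives the claim for $k\omega+E-D$. We may drop $E$ because $\cO(-1,-1)$ has no cohomology.
\end{proof}

\section{Paramodular forms in characteristic $p$}

\textbf{The supersingular curve.} Let $\Gamma'\subset\Gamma$ be the subgroup defined by the same condition at $3$ as $K'$, so that $\Gamma/\Gamma'=G$.

\begin{prop}\label{curve} There is a $G$-equivariant isomorphism $C\cong\Gamma'\backslash\coprod_\Delta C_\Delta$ over $\F$. Under it the nodes are the orbits of lattices $\Lambda$, and $\omega$ is the sheaf of differentials with at most simple poles at the rational points. Modulo $t^p$, the restrictions of the germs of $\omega^k$ at $\Lambda$ to the branches through $\Lambda$ are exactly the families $$P(tu)\Big(\frac{dt}{t-t^p}\Big)^k,\qquad P\text{ a polynomial on }\overline\Lambda_e\otimes\F.$$
\end{prop}
\begin{proof} By \cite{RZ}, Theorem 6.30 and strong approximation, the supersingular locus is the quotient by $\Gamma'$ of the reduced scheme underlying one component of a Rapoport--Zink space. The group $J$ acts on this scheme. Its irreducible components $\PP_\Delta\cong\PP^1$ and its nodes are indexed by the lattices of types $3$ and $1$, and incidence is inclusion (\cite{Yu}; \cite{Oki}, Theorem 1.1).

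Let $\sD$ be the crystalline cohomology at the node $\Lambda$, with its alternating form of type $(1,p)$. The kernel of $\wedge^2\sD\to W$, with the Pfaffian, is a $W$-lattice of type $1$ in the five-dimensional representation of $J$. The equality $\cE=\cH_2$ says that $\Ver(\sD)=p\sD^\vee$, and a symplectic basis then shows that $p^{-1}\wedge^2\Ver$ preserves this lattice. So it descends to $\Z_p$. Being fixed by the stabilizer of $\Lambda$, it is $\Lambda\otimes W$ for a fixed identification of the representation with $V^+\otimes W[1/p]$.

Let $\mathfrak m$ be the maximal ideal of the node. Then $\mathfrak m/\mathfrak m^p$ has nilpotent divided powers. So modulo $\mathfrak m^p$, fact (a) and the Pl\"ucker embedding identify $X$ with the quadric cone in $\PP(\Lambda\otimes\F)$ near its vertex $e$, and $\omega$ with $\cO(-1)$. The germs of $\omega^k$ become the expressions $P(x)(e+x)^{\otimes k}$. It remains to describe the branches in these coordinates. \\

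The line $\PP_\Delta$ carries Moret-Bailly's family \cite{MB}. That is, there are isogenies $A_0\to A\to A_1$ of degree $p$ whose composite is Frobenius, with $A_0$ and $A_1$ constant and superspecial, and $\PP_\Delta=\PP(\mathrm{Lie}\,A_0)$ parameterizes the first kernel. Let $\cN_1\subset\cN_3\subset\cH$ be the kernel of $\cH\to H^1_{dR}(A_0)$ and the image of $H^1_{dR}(A_1)$. These subbundles are horizontal and $\cN_1\subset\cE\subset\cN_3$. The quotient $\cN_3/\cN_1$ is the constant Hodge bundle of $A_0$, and $\cE/\cN_1$ is its tautological subbundle. In particular $\cN_1\cong\cO(p)$.

Modulo $\mathfrak m^p$ the $\cN_i$ are constant in the crystalline trivialization. The planes between their fibers form a ruling of the cone. So the branch is given by an isomorphism of $\PP_\Delta$ onto this ruling, equivariant under the stabilizer of the pair $(\Delta,\Lambda)$. The only ruling fixed by that group is $\{e+tu\}$. Inverting the projection of section 3 gives an equivariant isomorphism $\PP_\Delta\to C_\Delta$ which matches the two points named $\Lambda$.

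For another $\Lambda'\supset\Delta$, the common stabilizer of $\Lambda$ and $\Lambda'$ acts nontrivially on $C_\Delta$, since $p\ge5$. Its fixed points are $\Lambda$ and $\Lambda'$. So the isomorphism matches all $p+1$ nodes, and it is therefore independent of $\Lambda$. \\

A line bundle on $\PP^1$ has at most one connection. Hence the section of $\cN_1$ with divisor $p\cdot\infty$ is horizontal. It follows that $\omega=\cN_1\otimes(\cE/\cN_1)$ has a section with divisor $(p-1)\cdot\infty$ which is $e+tu$ modulo $t^p$. The sheaf of differentials with simple poles at the rational points also has degree $p-1$, and its section $dt/(t-t^p)$ has the same divisor.

Choose the isomorphism between the two bundles which gives $e$ residue $1$ at $\Lambda$. The stabilizer of $\Delta$ rescales this isomorphism by a character, which is trivial on pro-$p$ subgroups. These subgroups generate a group which is transitive on the nodes. So the normalization holds at every node, and the isomorphisms are $J$-equivariant. They send $e+tu$ to $dt/(t-t^p)$ modulo $t^p$.
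\end{proof}

\textbf{Extending sections.} We can now prove the first theorem.

\begin{proof}[Proof of Theorem \ref{T1}] By Proposition \ref{curve}, restriction to $C$ is multiplicative and sends $H^0(X,\omega^k)$ to $\Gamma'$-invariant families satisfying \eqref{glue}. We show that it is a bijection onto these families. The theorem then follows by taking $G$-invariants. Put $a=p-1-k\ge1$.

The bundle $k\omega-C$ has degree $-a$ on $Z_i$. So a form that vanishes on $C$ vanishes on $Z_1$ and $Z_2$. It is then divisible by the Hasse invariant, which has weight $p-1>k$, and hence it is zero. \\

Conversely, let $\eta$ satisfy \eqref{glue}. The polynomials $P_\Lambda$ give germs of $\omega^k$ at the nodes. On $Z_i$ the curves $C$ and $E$ meet transversally, so $\eta$ and these germs glue to a section of $k\omega$ on the divisor $C+(k+2)E$. The obstruction to extending it lies in $H^1(Z_i,-B_0)$, where by \eqref{num}
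$$B_0=C+(k+2)E-k\omega\equiv a\omega-bE,\qquad b=a-2+\tfrac2{p+1}.$$
Since $1\le a<p$, we have $-1<b<\frac{p-1}{p+1}a$. Choose a rational $\theta\in(0,1)$ with $0<b+\theta<\frac{p-1}{p+1}a$. Then $B=B_0-\theta E-\varepsilon D'$ is ample of degree $a$ by Lemma \ref{nef}, and $\lfloor-B\rfloor=-B_0$. The obstruction vanishes by Lemma \ref{vanish}(i). So $\eta$ extends to $Z_1$ and to $Z_2$.

Let $Z\subset X$ be the divisor of the Hasse invariant. The two extensions agree on $C=Z_1\cap Z_2$, so they define a section of $\omega^k$ on $Z$ outside the nodes. Since $Z$ is a Cohen--Macaulay surface, this section extends over the nodes. The obstruction to extending it to $X$ lies in $H^1(X,\omega^{-a})\subset H^1(\tX,-a\omega)$. This vanishes by Lemma \ref{vanish}(i) with $B=a\omega-\varepsilon(E+D')$.
\end{proof}

The bound $k\le p-2$ cannot be improved, because the Hasse invariant vanishes on $C$. In weight two the result takes the following form. Let $h$ be the number of $\Gamma$-orbits of lattices $\Lambda$. For $N=p$ it is asymptotic to $p^2/2880$.

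\begin{cor} $M_2(K(N);\F)$ embeds Hecke-equivariantly into the space of $\Gamma$-equivariant families of linear forms $\xi_\Lambda:\Lambda\to\F$, which has dimension at most $5h$. The image is cut out by three linear equations for each conic, together with the condition \eqref{glue} on the coefficients of $t^2$ and $t^3$.
\end{cor}
\begin{proof} Let $\xi_\Lambda$ be the differential at $e$ of the homogeneous function of degree $-2$ defined by $P_\Lambda$. Thus $\xi_\Lambda(e)=-2P_\Lambda(0)$, and $\xi_\Lambda|_{\Lambda_e}$ is the linear part of $P_\Lambda$. On a conic, $\eta$ is a section of a bundle of degree $2p-2$, and the $\xi_\Lambda$ prescribe its first-order jets at $p+1$ points. These $2p+2$ numbers determine $\eta$, and they come from a section exactly when three linear equations hold.
\end{proof}

\begin{ex} Let $N=p=7$ and $k=4$. There is one orbit of lattices $\Lambda$. Its stabilizer acts through the alternating group on $\overline\Lambda_e=\{x\in\F_7^5:\sum x_i=0\}$. The invariants of degree at most $5$ on the cone are spanned by $1$ and the elementary symmetric functions $\sigma_3,\sigma_4,\sigma_5$. The $50$ conics through $\Lambda$ form two orbits, represented by $u=(1,2,4,0,0)$ and $u=(3,3,1,1,-1)$.

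The first conic has octahedral symmetry. Its invariant $4$-differentials are power series in $t^3$ times $(dt/(t-t^7))^4$, and they are freely determined by the coefficients of $1$ and $t^3$. The second conic has dihedral symmetry of order $8$. Its invariant $4$-differentials are freely determined by the coefficients of $1,t,t^2,t^3$. The invariants $\sigma_4,\sigma_5$ vanish at the first $u$ but not at the second. So the coefficients of $1$ and $\sigma_3$ in $P_\Lambda$ are arbitrary and determine everything else. Hence $\dim R_4=2$, in agreement with the two generators of weight four found in \cite{Wi}.
\end{ex}

\textbf{Generators and relations.} It remains to bound the weights in a presentation.

\begin{proof}[Proof of Theorem \ref{T2}] Assume $p\ge7$, so that $p\nmid|G|$. By Lemma \ref{vanish}(ii), $H^1(X,\omega^k(-D))=0$ for $k\ge5$. This proves that cusp forms lift.

Let $M'=\bigoplus_kH^0(X,\omega^k)$ and let $\rho:\tX\to X^*=\mathrm{Proj}\,M'$ be the natural map. Lemma \ref{vanish}(ii) for large $k$ shows that $R^i\rho_*\cO(-D)=0$ for $i>0$. So the sequence
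$$0\to\rho_*\cO(-D)\to\cO_{X^*}\to\rho_*\cO_D\to0$$
is exact, and its first term has no higher cohomology after twisting by $\omega^k$ with $k\ge5$. By (b), $\rho_*\cO_D$ contains the sum of the sheaves $\cO_S(-\mathrm{cusps})$ over the boundary modular curves $S$, with a quotient of finite length. On $S$ the degree of $\omega^k(-\mathrm{cusps})$ exceeds that of $\Omega^1_S$ for $k\ge3$. Therefore $H^i(X^*,\omega^k)=0$ for $i>0$ and $k\ge5$.

By Zarhin's trick, $A^4\times(A^\vee)^4$ is principally polarized, and its Hodge line bundle is $\omega^8$. A fixed power of the Hodge bundle is globally generated on the minimal compactification of $\mathcal{A}_{16}$ over $\Z$ (\cite{FC}, V.2). Pulling back, we find an absolute constant $m$ and four $G$-invariant forms of weight $m$ without common zeros on $X$.

Then $M'$ is a finite module over the polynomial ring in these four forms, and its local cohomology vanishes in weights at least $5$. The same is true of its direct summand $M_*(K(N);\F)$. By Castelnuovo--Mumford regularity, this module has generators of weight at most $4m+4$ and relations of weight at most $5m+4$. Adding the multiplication table of the generators gives a presentation of the ring in weights at most $k_0=8m+8$. If $k_0\le p-2$, then Theorem \ref{T1} applies in all of these weights.
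\end{proof}

\section{Modular forms in characteristic zero}

From now on $n\ge3$ is arbitrary. This section does not use sections 4 and 5. \\

\textbf{The space $\fH$.} Let $\mathcal{Q}\subset\PP(V^+\otimes\mathbb{C}_p)$ be the quadric. For a lattice of type $1$ put
$$\fH_\Lambda=\{[e+\varpi x]:\ x\in\Lambda_e\otimes\mathfrak o,\ Q(x)=-1\}\subset\mathcal{Q}.$$
For a lattice of type $3$, let $\fH_\Delta\subset\mathcal{Q}$ consist of the points $[z]$ with $z\in p\Delta^\vee\otimes\mathfrak o$ whose image modulo $p\Delta\otimes\mathfrak o$ defines a point of $C_\Delta(\mathfrak o/p)$ at distance at least $|\varpi|$ from every rational point. Each frame gives a chart of $\fH_\Delta$:
$$z(t,v)=pu'+te+(t^2+pQ(v))u+pv,\qquad t\in\mathfrak o,\quad|t-t^p|\ge|\varpi|,\quad v\in U\otimes\mathfrak o.$$
If $t=\varpi T$, then $z(t,v)/t=e+\varpi x$ with
\begin{equation}\label{chart}
x=T^{-1}u'+\big(T+T^{-1}Q(v)\big)u+T^{-1}v.
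\end{equation}
So the part $|t|=|\varpi|$ of $\fH_\Delta$ is the part $|(x,u)|=1$ of $\fH_\Lambda$. We define $\fH$ by gluing the disjoint union of all $\fH_\Lambda$ and $\fH_\Delta$ along these parts, for the pairs $\Delta\subset\Lambda$ only.

This is a smooth connected rigid space with an action of $J$, and $\fH\to\mathcal{Q}$ is a local isomorphism. We put $\cA_k(\Gamma)=H^0(\fH,\cO(-k))^\Gamma$. The same construction for the ternary space $S=\langle e,u,u'\rangle\otimes\Q_p$ gives the usual affinoid covering of Drinfeld's half-plane $\fH(S)$. Adding $U$ to every lattice defines a map $\fH(S)\to\fH$.

\begin{lem}\label{mult} Let $Y$ be a smooth quadric of positive dimension over $\F_p$. A nonzero section of $\cO(d)$ over $\F$, with $d>0$, has order less than $d/2$ at some point of $Y(\F_p)$.
\end{lem}
\begin{proof} Let $\mu$ be the least order at a rational point, and let $\gamma_j$ be the supremum of $\mu/d$ in dimension $j$. Counting zeros gives $\gamma_1\le2/(p+1)\le1/3$. For $j\ge2$ there are at least $p^j$ smooth rational hyperplane sections. One of them occurs in the divisor with multiplicity $i\le d/p^j$. Removing it and restricting to it gives $\mu-i\le\gamma_{j-1}(d-i)$. So $\gamma_j\le\gamma_{j-1}+p^{-j}$, and hence $\gamma_j\le1/3+1/20$.
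\end{proof}

\begin{lem}\label{growth} If $\Gamma'\subset\Gamma$ has $r$ orbits on lattices of type $3$, then $\dim\cA_k(\Gamma')\le r(kp+1)^n$ for all $k\ge0$.
\end{lem}
\begin{proof} Let $\|f\|_\Lambda$ be the supremum of $|f(e+\varpi x)|$, and let $\|f\|_\Delta$ be the supremum of $|f(z(t,v))|$ over $|t-t^p|=1$. Scale a nonzero $f\in\cA_k(\Gamma')$ so that the largest of these finitely many numbers is $1$. In a frame, expand
$$f(z(t,v)/t)=\sum_{i\in\Z}f_i(v)t^i,\qquad|\varpi|\le|t|<1.$$
Then $\|f_i\|\le\|f\|_\Delta\le1$ and $\|f_i\|\,|\varpi|^i\le\|f\|_\Lambda\le1$.

Suppose that $\|f\|_\Lambda=1$. The reduction $\bar f$ is a nonzero function on the affine quadric $Q(x)=-1$. By the first inequality it contains no positive power of $T$ in any of the charts \eqref{chart}. Write $\bar f=P/s^d$ on the projective quadric $Q(x)+s^2=0$, with $P$ not divisible by $s$. Near $[u]$ we have local coordinates $s$ and $x_U$, normalized by the coefficient of $u$. By \eqref{chart} their leading terms are $T^{-1}$ and $T^{-2}v$, which are algebraically independent. So $P|_{s=0}$ has order at least $d/2$ at every rational point $[u]$, and Lemma \ref{mult} gives $d=0$. Thus $\bar f$ is constant, $\|f_0\|=1$, and $\|f\|_\Delta=1$.

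It follows that $\max_\Delta\|f\|_\Delta=1$ in every case. The reduction of $f(z(t,v))$ is a polynomial in $v$. Its coefficients of degree $j$ are rational sections of a bundle of degree $-2k-2j$ on $C_\Delta$, regular outside the rational points. Their poles have order at most $k$, because $\|f_i\|<1$ for $i<0$. So for each $\Delta$ the reductions lie in a space of dimension at most $(kp+1)^n$. Finally, every finite-dimensional subspace of $\cA_k(\Gamma')$ has a basis with independent reductions, by Gaussian elimination.
\end{proof}

\textbf{Inverting the period map.} We recall the basic local Shimura variety of $\mathrm{GSpin}(V_p)$ from \cite{SW}, lectures 23--25. Over the admissible open subset of $\mathcal{Q}$ there is a $J$-equivariant pro-\'etale $\mathrm{GSpin}(V_p)$-torsor $\mathcal{P}$, and the local Shimura variety of level $K$ is $\mathcal{P}/K$. The representation $\mathrm{Cl}(V_p)$ gives an isocrystal $\mathbb{D}$ of slope $1/2$ with an action of $\mathrm{Cl}(V_p^+)$. Its filtration at $[z]$ is $z\mathbb{D}$. If a $p$-divisible group has this filtered isocrystal, then $[z]$ is admissible, and the rational Tate module is the fiber of the local system attached to $\mathcal{P}$ and $\mathrm{Cl}(V_p)$.

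\begin{prop}\label{section} The image of $\fH$ is admissible, and over $\fH$ the torsor $\mathcal{P}$ has a $J$-equivariant reduction to a compact open subgroup $K$.
\end{prop}
\begin{proof} Since $\fH$ is connected, it is enough to construct a $J$-equivariant family of $p$-divisible groups with filtration $z\mathbb{D}$ and to take its Tate module. We use covariant Dieudonn\'e modules. Fix a frame. We have $\mathrm{Cl}(S)=M_2(\Q_p)\otimes\Q_p(\pi)$ with $\pi^2=p$ and
$$ae+bu+cpu'=\pi\begin{pmatrix}a&-c\\b&-a\end{pmatrix}.$$
The vectors of $U$ commute with $M_2(\Q_p)$ and anticommute with $\pi$. So $\mathbb{D}=\mathbb{D}'\oplus\mathbb{D}'$, where $\pi$ and $U$ act on $\mathbb{D}'$. The operator $\pi^{-1}\Ver$ has slope zero and normalizes the order generated by $\pi$ and $U$. Hence there is a lattice $\sD\subset\mathbb{D}'$, stable under this order, with $\Ver(\sD)=\pi\sD$.

The lattice $\pi\sD\oplus\pi\sD$ belongs to the square of a superspecial $p$-divisible group $A_0$. Divide $A_0^2$ by the subgroup of its Frobenius kernel with Lie algebra $(1,t)\otimes\mathrm{Lie}\,A_0$. This gives a family over $C_\Delta=\PP^1$ with crystal
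$$\sD_t=\{[d,d']:\ d,d'\in\sD\otimes W\langle t\rangle\},\qquad\text{where }[d,d']=(d,\,t^pd+\pi d').$$
Write $\sD=\sD'\oplus\pi\sD'$ and $\delta=t-t^p$. The Hodge filtration is spanned by the vectors $[\pi d,\delta d]$ and $[0,\pi d]$ with $d\in\sD'$.

The fiber $\sD_0=\sD\oplus\pi\sD$ is stable under $\Lambda$ and satisfies $e\sD_0=\Ver(\sD_0)$. The reflections described in section 3 show that the stabilizer of $\Lambda$ in $J$ preserves $\sD_0$. They also show that the stabilizer of $\Delta$ preserves $\sD\oplus\sD$ and acts on $\F^2\otimes\sD/\pi\sD$ by tensor products $g\otimes g'$, where $g$ induces the action on $C_\Delta$. So the family is equivariant, and $J$ transports it to all other lattices. \\

The ideal $(\varpi)$ has topologically nilpotent divided powers, since $p\ge5$. By Grothendieck--Messing theory \cite{Me}, we only have to check that $z\mathbb{D}$ meets the crystal in a direct summand which lifts the Hodge filtration modulo $\varpi$.

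On $\fH_\Lambda$ we deform the constant group $\sD_0$. Here $z^2=0$ and $z\equiv e$ modulo $\varpi$, so $z\sD_0$ is such a summand. On $\fH_\Delta$ we deform the pullback of the family over $C_\Delta$. Applying $z(t,v)$ to the second copy of $\mathbb{D}'$ shows that $z\mathbb{D}$ consists of the vectors $(d,\,td+\pi vd)$. For $d\in\sD'$ it therefore contains
$$[\pi d,\ \delta d-\pi vd]\qquad\text{and}\qquad\Big[\frac p\delta d,\ \pi d+\frac p\delta vd\Big].$$
The function $p/\delta$ is divisible by $\varpi$ on $\fH_\Delta$. So as $d$ runs through a basis of $\sD'$, these vectors are integral and reduce to a basis of the Hodge filtration. Where $|t|=|\varpi|$, both constructions deform the same group by the same filtration, so they agree.
\end{proof}

\begin{lem}\label{monodromy} The monodromy group $\Pi\subset K$ of this torsor over $\fH$ contains the stabilizer $K^1\subset\Spin(V_p)$ of a lattice $L_p\cong L\otimes\Z_p$.
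\end{lem}
\begin{proof} Write $\Lambda_e=\Z_pw\perp U_1$, and take as base point an isotropic line of the plane $\langle e,w\rangle$ in $\fH_\Lambda$. The local system of quadratic spaces splits at this point as $V_p=\langle e',w'\rangle\perp U_1[1/p]$. By Witt cancellation, the plane $\langle e',w'\rangle$ is $\langle e,w\rangle$ scaled by a nonsquare unit. Put $L_p=\Z_pe'\perp\Z_pw'\perp U_1$.

Let $v\in U_1$ be such that $\langle w',v\rangle$ is anisotropic modulo $p$. Then $\langle w,v\rangle$ is split, so the Drinfeld half-plane of $\langle e,w,v\rangle$ maps to $\fH$ through the base point. Over it $\mathcal{P}$ is induced from Drinfeld's tower. The geometric components of that tower are given by the reduced norm (\cite{BZ}; see \cite{Ta}, section 7.3). So $\Pi$ contains the compact group $\Spin(\langle e',w',v\rangle)$. We show that these groups topologically generate $K^1$. \\

Let $\overline L=(\Z_pw'\perp U_1)/p$ and $K_j=K^1\cap(1+e'^j\,\mathrm{Cl}(L_p))$. Then $K^1/K_1=\Spin(\overline L)$. The quotient $K_j/K_{j+1}$ is $\overline L$ for odd $j$ and $\wedge^2\overline L$ for even $j$. The commutator with $K_1/K_2$ is the wedge product or the contraction, and both are surjective. The image of $\Pi\cap K_1$ in $\overline L$ contains all the planes $\langle w',v\rangle$, which span $\overline L$. Hence $K_1\subset\Pi$.

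Let $\overline\Pi\subset\Spin(\overline L)$ be generated by the spin groups of these planes. Let $\Sigma$ be the set of $a\in\overline L$ with $Q(a)=Q(w')$ and $aw'^{-1}\in\overline\Pi$, and put $c(a,b)=(a,b)/2Q(w')$. The set $\Sigma$ is stable under the isometries that fix $w'$. If $a,b\in\Sigma$, then $$aba^{-1}=2c(a,b)a-b\in\Sigma.$$ A circle in an anisotropic plane has $p+1\ge6$ points, so $\Sigma$ contains $\pm w'$ and a vector $a$ with $c(a,w')\neq0,\pm1$.

Let $a$ run through its orbit under the isometries that fix $w'$. For fixed $b$ in this orbit, $c(a,b)$ takes every value, since $U_1$ has rank at least three. So $c(aba^{-1},w')$ takes every value. By Witt's theorem, $\Sigma$ then contains every $b$ with $Q(b)=Q(w')$ and $c(b,w')\ne\pm1$. For the remaining $b\ne\pm w'$ of this norm, $c(a,b)$ takes at least $p-1$ values. So some $aba^{-1}$ lies in $\Sigma$, and hence so does $b$.

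Thus $\overline\Pi$ contains $ab^{-1}$ whenever $Q(a)=Q(b)=Q(w')$. These elements generate a noncentral subgroup normalized by $\mathrm{O}(\overline L)$, which must be $\Spin(\overline L)$.
\end{proof}

The group $K^1$ fixes a unique point of the building. So $K$ lies in the maximal compact subgroup $K_p$ attached to $L_p$, and we obtain a $J$-equivariant \'etale map $\fH\to\mathcal{P}/K_p$. \\

\textbf{Algebraicity.} We use the uniformization of the basic locus. It gives \'etale maps from $\mathcal{P}/K_p$ to the Shimura varieties of $\mathrm{GSpin}(V)$ of neat level $K_pK^p$. These maps are compatible in $K^p$ and equivariant for $\mathrm{GSpin}(V^+)(\Q)$. They pull back $\omega$ to $\cO(-1)$ and the tower of levels at $p$ to $\mathcal{P}$. See \cite{RZ}, Theorem 6.36 for $n=3$, and \cite{Oki}, section 8, or \cite{PR}, Theorem 4.10.6 together with \cite{GLX}, in general.

Let $\mathcal{D}$ be the complex domain of $V$. For a small compact open subgroup $H\subset\Spin(V)(\mathbb{A}_f^p)$ put
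$$X_H=\big(\Spin(V)(\Q)\cap HK^1\big)\backslash\mathcal{D},\qquad\Gamma_H=\Spin(V^+)(\Q)\cap H.$$
The group $\mathrm{GSpin}(V)(\mathbb{A}_f^p)$ is transitive on the components of the prime-to-$p$ tower. So for a suitable identification of $V^+$ and $V$ over $\mathbb{A}_f^p$, which fixes the choice of $\Lambda_0$, we get compatible $\Gamma_H$-invariant \'etale maps $\Theta:\fH\to X_H$. They embed the ring $M_*(H)$ of modular forms on $X_H$ into the domain $\cA_*(\Gamma_H)$.

\begin{proof}[Proof of Theorem \ref{T3}] Let $\cF_H\subset\cF_H'$ be the fields of quotients of forms of equal weight in these two rings. Let $\cF\subset\cF'$ be their unions over all $H$. We first show that $\cF=\cF'$. \\

Fix a neat $H_0$. For $H\subset H_0$ we have $\dim M_k(H)\sim c_1[H_0:H]k^n$ with $c_1>0$. Lemma \ref{growth} gives $\dim\cA_k(\Gamma_H)\le c_2[H_0:H]k^n$ for $k\ge1$. Hence $[\cF_H':\cF_H]\le c_2/c_1$ for every $H$, and $\cF'=\cF(\phi)$ is a finite extension of $\cF$. Choose $H$ so that the minimal polynomial of $\phi$ is defined over $\cF_H$. Let $Y\to X_H$ be the normalization in $\cF_H(\phi)$.

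The pullback of the branch locus to $\varprojlim X_H$ depends only on $\cF'/\cF$. It is therefore stable under $\Spin(V^+)(\Q)$ as well as $H$. By strong approximation these groups generate $\Spin(V)(\mathbb{A}_f^p)$. So the preimage of the branch locus in $\mathcal{D}$ is a proper analytic subset which is stable under $\Spin(V)(\Q)\cap K^1$. This group is dense in the real group, so the subset is empty. Thus $Y\to X_H$ is \'etale, and $\phi$ defines a lift of $\Theta$ to $Y$.

The group $\Spin(V)$ is isotropic over $\Q$ and has real rank two, so its congruence kernel is trivial \cite{Ra,PrR}. Hence $Y$ corresponds to an open subgroup of $H\times K^1$. By the existence of the lift and Lemma \ref{monodromy}, this subgroup contains $K^1$. So $Y$ is one of the $X_{H'}$, and the minimal polynomial of $\phi$ has a root in $\cF$. This proves that $\cF'=\cF$. \\

Every $f\in\cA_k(\Gamma)$ is now a rational section of $\omega^k$ on some $X_H$, regular on $\Theta(\fH)$. We claim that $\Theta(\fH)$ meets every divisor of $X_H$. By weak approximation we may take the ternary space $S$ to be defined over $\Q$. The quotient of $\fH(S)$ by $\Gamma_H\cap\Spin(S)$ is then a projective curve \cite{BC}. So $\Theta(\fH)$ contains an algebraic curve, and its preimage in $\mathcal{D}$ contains a holomorphic disc. As above, this preimage is stable under a dense subgroup of the real group. The real group is transitive on $\mathcal{D}$ with irreducible isotropy representation. So some real translate of the disc meets a given divisor transversally at a smooth point, and all nearby translates meet it too. This proves the claim.

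Therefore $f$ has no poles, and it is a modular form by the Koecher principle. We may take $H$ to be normal in the compact open subgroup that defines $\Gamma_L$ and $\Gamma$ away from $p$. By strong approximation both groups surject onto the quotient of this subgroup by $H$. So invariance under $\Gamma$ is the same as invariance under $\Gamma_L$, and $\cA_k(\Gamma)=M_k(\Gamma_L)$.
\end{proof}

\end{document}
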